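\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[all]{xy}
\usepackage[textwidth=160mm,hcentering]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\cat}{\mathbf}
\newcommand{\oper}{\mathscr}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ho}{\mathrm{Ho}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\colim}{\operatorname*{colim}}
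\newcommand{\Cob}{\cat{Cob}}
\newcommand{\hCob}{\widehat{\cat{Cob}}}
\newcommand{\Man}{\cat{Man}}
\newcommand{\hMan}{\widehat{\cat{Man}}}
\newcommand{\Mor}{\cat{Mor}}
\newcommand{\Cosp}{\cat{Cospan}}
\newcommand{\Spc}{\cat{S}}
\newcommand{\MT}{\mathit{MT}}
\newcommand{\DS}{\mathit{DS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\un}{\mathbb{I}}

\title{Cobordisms, bimodules and invertible field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The field theories defined by algebras over the little $d$-disks operad factor through a cobordism category in which each cobordism is replaced by its bimodule of configuration spaces. For $d\geq 5$, we show that the difference between this category and the geometric one is measured by an invertible field theory. Its classifying space is the product of the Madsen--Tillmann space and a double delooping of the Disc-structure space. A family of such bimodules comes from a smooth bundle exactly when one class in a twisted generalized cohomology group vanishes. We deduce a Madsen--Weiss theorem for the embedding calculus approximation of diffeomorphism groups.
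\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

One way to study a $d$-manifold $W$ is to record the spaces of embeddings of finitely many disks into it. These spaces form a right module $E_W$ over an operad of little disks, and factorization homology depends on $W$ only through this module. If $W$ is a cobordism, then $E_W$ is a bimodule over two algebras attached to its ends. In \cite{Hor}, Horel assembles these bimodules into a category $\hCob_d$, the embedding calculus approximation of the cobordism category $\Cob_d$. The field theory that he associates to an $\oper{E}_d$-algebra is defined on the framed version of $\hCob_d$.

This leaves the problem of describing the functor $E:\Cob_d\to\hCob_d$. On spaces of morphisms it is given by the maps
\[B\Diff_\partial(W)\to B\Aut_\partial(E_W),\]
where $\Aut_\partial(E_W)$ is the group of homotopy automorphisms of the bimodule. The fiber $S(E_W)$ of $E$ over the morphism $E_W$ is the Disc-structure space of Krannich and Kupers \cite{KK}. They proved that it is often not contractible, so that $E$ is not an equivalence. In this paper we determine how these fibers fit together when $d\geq 5$.

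Our first result is the analogue for $\hCob_d$ of the theorem of Galatius, Madsen, Tillmann and Weiss. To each tangential structure $\theta:B\to BO(d)$ we functorially attach a connective spectrum $\DS\theta$. It depends only on the tangential $2$-type of $\theta$, and its infinite loop space is $S(E_W)$ for every compact $W$ of that $2$-type (see \ref{structure theorem}). We prove that there is a natural equivalence of infinite loop spaces
\[|\hCob_\theta|\simeq\Omega^{\infty-1}\MT\theta\times\Omega^{\infty-2}\DS\theta\]
under which $E$ is the inclusion of the first factor (see \ref{main theorem}). The first projection extends the parametrized Pontryagin--Thom construction from bundles of manifolds to families of bimodules.

The second projection is an invertible field theory $\alpha$ on $\hCob_\theta$ which is trivialized on manifolds. Our second result is that it is a complete obstruction. If the morphism $X$ of $\hCob_\theta$ has the $2$-type of $\theta$, then
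\[\{\text{cobordisms with bimodule }X\}\simeq\{\text{nullhomotopies of }\alpha(X)\}\]
(see \ref{obstruction theorem}). It follows that a family of bimodules, each equivalent to some $E_W$, comes from a smooth bundle if and only if a single cohomology class of the base vanishes (see \ref{families}). This holds for all compact manifolds of dimension at least $5$ and over any base. There is no stable range and no hypothesis on the fundamental group.

These results have concrete consequences. If the pair $(W,\partial W)$ is $1$-connected, then the homomorphism $\pi_0\Diff_\partial(W)\to\pi_0\Aut_\partial(E_W)$ has central kernel, and every commutator or Samelson product in $\pi_*\Aut_\partial(E_W)$ is realized by diffeomorphisms (see \ref{principal}). In even dimensions we identify the stable homology of the spaces $B\Aut_\partial(E_W)$, with an explicit range for connected sums of copies of $S^n\times S^n$ (see \ref{stable homology} and \ref{finite genus}).

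The geometric part of the proof does not mention embedding calculus. We consider any functor on the category of compact $\theta$-manifolds and embeddings that inverts the embeddings preserving the tangential $2$-type. We show that its colimit is its value on any manifold which is $2$-connected over $B$ (see \ref{colimit theorem}). Applied to all the powers of the structure space, this gives the delooping. Duality in the cobordism category then identifies the delooping with the fiber of $|E|$. Finally we let $\theta$ vary. The fiber depends only on the $2$-type of $\theta$ while $|\Cob_\theta|$ is excisive in $\theta$, and this forces the map between them to be null.

We do not compute the homotopy groups of $\DS\theta$, and we prove nothing in dimensions $3$ and $4$.

\subsection*{Related work}

The closest work is \cite{KK}. We use its construction of the functor $E$, complemented in \cite{KKop}, and its theorem that the structure space depends only on the tangential $2$-type. That paper also gives each structure space an infinite loop structure when $d\geq 8$, and in some cases when $d\geq 6$, by means of operads with homological stability. Its authors point out that this structure is less functorial than the space itself. Our construction is different, works for $d\geq 5$ and is functorial. The survey \cite{Kup} describes the general program of comparing manifolds with their modules.

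Ebert and Randal-Williams \cite{ERW} combine surgery invariance with Quillen's Theorem B to deloop spaces of positive scalar curvature metrics by a cobordism category. We follow the same general pattern. The resolutions in Section 2 are modeled on the parametrized surgery of Galatius and Randal-Williams \cite{GRW14}, and the splitting uses Goodwillie's construction $T_1$ from \cite{Goo}. The obstruction class is an analogue of Ranicki's total surgery obstruction \cite{Ran}.

Tautological classes in embedding calculus were studied by Prigge \cite{Pri}, and a form of Atiyah duality for Disc-presheaves is proved in \cite{KKM}. Both are related to our first projection, but we do not use them.

\subsection*{Conventions}

\begin{itemize}
\item We fix $d\geq 5$. Manifolds are smooth, and corners are rounded without comment.
\item Categories are $\infty$-categories and are written in boldface. The category of spaces is $\Spc$. Limits, colimits and fibers are homotopy ones.
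\item $|\cat{C}|$ is the classifying space of $\cat{C}$. A functor is \emph{cofinal} if restricting along it preserves colimits.
\item A map is \emph{$k$-connected} if its fibers are $(k-1)$-connected. Every map is $(-1)$-connected. If $g\circ f$ is $k$-connected and $f$ is $(k-1)$-connected, then $g$ is $k$-connected.
\item We identify grouplike $\oper{E}_\infty$-spaces with connective spectra, and write $\Omega^{\infty-n}Y$ for $\Omega^\infty\Sigma^nY$.
\item For $\theta:B\to BO(d)$, the spectrum $\MT\theta$ is the Thom spectrum of the negative of the vector bundle classified by $\theta$.
\end{itemize}

\section{The cobordism category of bimodules}

In this section we define the categories to be compared and state the two results of Krannich and Kupers on which we rely.

\subsection{Disc-presheaves}

Let $\cat{Disc}_d$ be the category of finite disjoint unions of copies of $\R^d$ and smooth embeddings. Presheaves on it form a symmetric monoidal category under Day convolution. A $d$-manifold $W$ defines the presheaf $E_W=\Emb(-,\interior W)$. It is \emph{unital}, meaning that its value on $\varnothing$ is contractible. A presheaf $X$ has an underlying space over $BO(d)$, namely
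\[\tau X=X(\R^d)_{hO(d)}.\]
For $X=E_W$, this is $W$ with the classifying map of its tangent bundle.

Let $\Mor_d$ be the symmetric monoidal category of associative algebras in unital presheaves, with bimodules as morphisms. Let $\Cob_d$ be the category of closed $(d-1)$-manifolds and compact cobordisms, with mapping spaces $\bigsqcup_WB\Diff_\partial(W)$.

\begin{theo}[{\cite[Section 3]{KK}, \cite[Theorem A]{KKop}}]\label{functor E}
There are symmetric monoidal functors
\[\Cob_d\longrightarrow\Mor_d\stackrel{\tau}{\longrightarrow}\Cosp(\Spc_{/BO(d)}).\]
The first sends $P$ to the algebra $E_{P\times\R}$ and a cobordism $W$ from $P$ to $Q$ to the bimodule $E_W$. The composite sends $W$ to the cospan $P\to W\leftarrow Q$ equipped with the tangent bundle of $W$.
\end{theo}

\begin{cons}
Let $\cat{I}$ be the quotient of $\Ho(\Cob_d)$ in which two parallel morphisms are identified if they have the same image in $\Ho(\Mor_d)$. We define a symmetric monoidal category
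\[\hCob_d=\Mor_d\times_{\Ho(\Mor_d)}\cat{I}.\]
Its objects are the closed $(d-1)$-manifolds. Its space of morphisms from $P$ to $Q$ is the space of those bimodules which are equivalent to $E_W$ for some cobordism $W$ from $P$ to $Q$. The component of $E_W$ is denoted $B\Aut_\partial(E_W)$. Theorem \ref{functor E} provides a symmetric monoidal functor $E:\Cob_d\to\hCob_d$.
\end{cons}

\subsection{Tangential structures}

\begin{defi}
For $\theta:B\to BO(d)$, we define $E:\Cob_\theta\to\hCob_\theta$ by pulling back $\Cob_d\to\hCob_d$ along
\[\Cosp(\Spc_{/B})\to\Cosp(\Spc_{/BO(d)}).\]
\end{defi}

This is a symmetric monoidal functor which depends functorially on $\theta\in\Spc_{/BO(d)}$. It is a base change of $\Cob_d\to\hCob_d$. In particular it is essentially surjective, and surjective on the components of mapping spaces. The category $\Cob_\theta$ is the usual cobordism category of $\theta$-manifolds, and all of its objects have duals. By \cite{GMTW}, there is an equivalence, natural in $\theta$,
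\begin{equation}\label{GMTW}
|\Cob_\theta|\simeq\Omega^{\infty-1}\MT\theta.
\end{equation}
It respects the infinite loop structures \cite{Ngu}.

\begin{rem}
By the smoothing theory part of \cite[Theorem A]{KKop}, the morphisms of $\hCob_\theta$ are bimodules in right modules over the $\theta$-framed little disks operad. For $B=*$ this operad is $\oper{E}_d$, and $\hCob_\theta$ is the $\infty$-categorical form of the category $f\hCob_d$ of \cite{Hor}, restricted to compact manifolds.
\end{rem}

\begin{defi}
A map $A\to B$ over $BO(d)$ is a \emph{$2$-equivalence} if it is bijective on $\pi_0$ and if, at each base point, it is bijective on $\pi_1$ and the groups $\pi_2A$ and $\pi_2B$ have the same image in $\pi_2BO(d)=\mathbb{Z}/2$.
\end{defi}

These are the equivalences of tangential $2$-types of \cite{KK}. They satisfy the two-out-of-three property and include the $2$-connected maps. Let $B\to LB\to BO(d)$ be the Moore--Postnikov factorization in which the first map is $2$-connected and the second is injective on $\pi_2$ and bijective on higher homotopy groups. Then $A\to B$ is a $2$-equivalence if and only if $A\to LB$ is $2$-connected.

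\subsection{The structure space}

\begin{defi}
The \emph{structure space} $S(X)$ of a morphism $X:P\to Q$ of $\hCob_\theta$ is the fiber over $X$ of the map $\Cob_\theta(P,Q)\to\hCob_\theta(P,Q)$.
\end{defi}

This space is not empty and does not depend on the $\theta$-structure of $X$. By duality, it does not change if we regard $X$ as a morphism from $\varnothing$ to $P^\vee\sqcup Q$. We are thus led to the symmetric monoidal categories
\[\Man_\theta=(\Cob_\theta)_{\varnothing/},\qquad \hMan_\theta=\Cob_\theta\times_{\hCob_\theta}(\hCob_\theta)_{\varnothing/}.\]
An object of $\hMan_\theta$ is a module $X$ whose boundary is an actual manifold, and a morphism glues an actual cobordism to that boundary. We write $\Man_d$ and $\hMan_d$ when $\theta$ is the identity.

By isotopy extension, $\Man_d$ is the category of compact $d$-manifolds with mapping spaces
\[\Emb(M,\interior N)\simeq\Emb(\interior M,\interior N).\]
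An embedding corresponds to its complementary cobordism. We may therefore specify objects and morphisms of $\Man_d$ by their interiors.

\begin{prop}\label{fibrations}
The functors $\Man_\theta\to\Man_d$ and $\hMan_\theta\to\hMan_d$ are the right fibrations classified by $\Map_{/BO(d)}(\tau(-),B)$. The functor $p:\Man_\theta\to\hMan_\theta$ induced by $E$ is a left fibration with fiber $S(X)$ over $X$, and is the base change of $\Man_d\to\hMan_d$.
\end{prop}

\begin{proof}
A chain of composable cospans, together with all its composites, is a diagram with a terminal vertex. Lifting the diagram to $\Spc_{/B}$ is the same as lifting that vertex. This proves the first claim and the statement about base change. Both $\Man_\theta$ and $\hMan_\theta$ are left fibrations over $\Cob_\theta$, with fibers $\Cob_\theta(\varnothing,P)$ and $\hCob_\theta(\varnothing,P)$. A map between left fibrations is a left fibration.
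\end{proof}

In particular $S$ is a functor $\hMan_\theta\to\Spc$. The proposition also shows that a morphism $M\to N$ in $\Man_\theta$ is a \emph{$\theta$-embedding}. By this we mean an embedding $M\to\interior N$ with a path from the $\theta$-structure of $M$ to the one pulled back from $N$.

\begin{defi}
A functor $F:\Man_\theta\to\Spc$ is \emph{surgery invariant} if it sends every embedding which is a $2$-equivalence to an equivalence.
\end{defi}

The next statement is the form for embeddings of \cite[Theorem A]{KK}. It is the only place where convergence of embedding calculus enters our argument.

\begin{theo}[{\cite[Section 5]{KK}}]\label{invariance}
For $d\geq 5$, the functor $M\mapsto S(E_M)$ is surgery invariant.
\end{theo}

\section{Surgery invariant functors}

In this section we compute the colimit of a surgery invariant functor. We say that a space is \emph{$2$-finite} if it receives a $2$-connected map from a finite complex, and we assume that $B$ is $2$-finite. The tools from homotopy theory that we need are stated in the appendix. We also use two classical facts, for $0\leq k\leq 2$.

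\begin{itemize}
\item[(F)] A $(k-1)$-connected map from a finite complex to a $2$-finite space can be made $k$-connected by attaching finitely many $k$-cells to its source \cite{Wal}.
\item[(G)] Let $V$ be a compact $d$-manifold and $P$ a union of components of $\partial V$. Finitely many maps $(D^k,S^{k-1})\to(V,P)$ can be deformed to disjoint neat embeddings which miss any given finite collection of neatly embedded $k$-disks. This is general position, since $2k<d$.
\end{itemize}

\subsection{Removing disks}

For $-1\leq k\leq 2$, let $\Man^k_\theta$ be the full subcategory of $\Man_\theta$ spanned by the manifolds $M$ for which $\partial M\to M$ is $k$-connected. Thus $\Man_\theta^{-1}=\Man_\theta$.

\begin{prop}\label{removing}
Let $0\leq k\leq 2$. Every object of $\Man^{k-1}_\theta$ receives a $2$-connected embedding from an object of $\Man_\theta^k$. If $F$ is surgery invariant, its restriction to $\Man_\theta^{k-1}$ is the left Kan extension of its restriction to $\Man_\theta^k$.
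\end{prop}

\begin{proof}
Fix $M$ in $\Man^{k-1}_\theta$. Let $Z_0$ be the set of neat submanifolds $C\subset M$ which are finite disjoint unions of closed $k$-disks and for which $\partial M\cup C\to M$ is $k$-connected. Let $Z_q$ be the set of $(q+1)$-tuples of pairwise disjoint elements of $Z_0$. For a simplex $\sigma=(C_0,\ldots,C_q)$ of this semi-simplicial set, let $C_\sigma$ be the union of the $C_i$. Let $M_\sigma$ be the complement of an open regular neighborhood of $\partial M\cup C_\sigma$. We identify its interior with $\interior M-C_\sigma$. Inclusions of these open sets make $\sigma\mapsto M_\sigma$ a contravariant functor from the category of simplices of $Z_\bullet$ to $(\Man_d)_{/M}\simeq(\Man_\theta)_{/M}$.

(1) We claim that $M_\sigma\to M$ is $2$-connected and that $M_\sigma$ lies in $\Man_\theta^k$. Let $\nu$ be the closed regular neighborhood. It is built from $\partial M_\sigma$ with handles of index $d-k\geq 3$. Hence $\partial M_\sigma\to\nu$ and $M_\sigma\to M$ are $2$-connected. The map $\nu\to M$ is $k$-connected, since up to homotopy $\nu$ is obtained from $\partial M\cup C_0$ by attaching $k$-cells. For $k\leq 1$ this proves the claim. For $k=2$ it shows that $\partial M_\sigma\to M_\sigma$ is bijective on $\pi_0$ and $\pi_1$. By excision, $H_i(M_\sigma,\partial M_\sigma)\cong H_i(M,\nu)$ vanishes for $i\leq 2$ with any local coefficients. The relative Hurewicz theorem in the universal covers finishes the argument.

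(2) Let $A$ be in $\Man_\theta^k$ and let $e:A\to\interior M$ be an embedding. We claim that the semi-simplicial subset $Z^e_\bullet$ of simplices with $C_\sigma\cap e(A)=\varnothing$ is contractible. Put $V=M-e(\interior A)$. The map $V\to M$ is a cobase change of $\partial A\to A$, so it is $k$-connected. By (F), finitely many cells $(D^k,S^{k-1})\to(M,\partial M)$ make $\partial M\to M$ a $k$-connected map. We deform them into $V$ relative to their boundaries. By (G), we get a vertex of $Z^e_\bullet$ which is disjoint from any given finite set of vertices. The claim follows from \ref{flag}.

Taking $A=\varnothing$, we see that $Z_\bullet$ is contractible. In particular it is not empty, and the first statement follows from (1).

(3) The spaces $\Emb(A,\interior M-C_\sigma)$ are open in $\Emb(A,\interior M)$. Those which contain a given $e$ are indexed by the simplices of $Z_\bullet^e$. By (2) and \ref{van Kampen}, their colimit is $\Emb(A,\interior M)$. Pulling back to the space of $\theta$-embeddings, we obtain an equivalence of presheaves on $\Man_\theta^k$
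\[\colim_\sigma\Map_{\Man_\theta}(-,M_\sigma)\simeq\Map_{\Man_\theta}(-,M).\]
The value at $M$ of the left Kan extension is the coend of this presheaf with $F$. The $M_\sigma$ lie in $\Man_\theta^k$, so this coend is $\colim_\sigma F(M_\sigma)$. Each map $F(M_\sigma)\to F(M)$ is an equivalence by (1), and the indexing category is contractible. Hence the colimit is $F(M)$.
\end{proof}

\subsection{Attaching handles}

For $-1\leq k\leq 2$, let $\cat{A}^k$ be the full subcategory of $\Man^2_\theta$ spanned by the manifolds whose structure map $M\to B$ is $k$-connected. Thus $\cat{A}^{-1}=\Man_\theta^2$.

\begin{prop}\label{attaching}
For $0\leq k\leq 2$, the inclusion $\cat{A}^k\to\cat{A}^{k-1}$ is cofinal.
\end{prop}

\begin{proof}
Fix $M$ in $\cat{A}^{k-1}$. By Quillen's Theorem A \cite[Theorem 4.1.3.1]{HTT}, we must show that
\[\colim_{N\in\cat{A}^k}\Map_{\Man_\theta}(M,N)\]
is contractible. We do this by resolving $\Map_{\Man_\theta}(M,-)$ by functors which are corepresentable on $\cat{A}^k$.

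(1) Let $Y_0$ be the set of pairs $y=(\phi,\ell)$ of the following kind. The first entry is an embedding
\[\phi:\{1,\ldots,r\}\times S^{k-1}\times D^{d-k}\to\partial M\]
for some $r\geq 0$. We write $M_y$ for the result of attaching $r$ handles of index $k$ along $\phi$. The second entry is an extension of the $\theta$-structure of $M$ to $M_y$ for which $M_y\to B$ is $k$-connected. Let $Y_q$ be the set of $(q+1)$-tuples of such pairs whose attaching spheres $\phi(\{1,\ldots,r\}\times S^{k-1}\times 0)$ are pairwise disjoint. We claim that $Y_\bullet$ is contractible.

By (F), finitely many cells $(D^k,S^{k-1})\to(B,M)$ make $M\to B$ a $k$-connected map. Since $\partial M\to M$ is $2$-connected, their attaching maps can be deformed into $\partial M$. By general position, we can make them disjoint embeddings which miss any given finite collection of attaching spheres. Each cell trivializes $TM$ along its attaching sphere. The normal bundle of that sphere in $\partial M$ is therefore stably trivial, and hence trivial. The map $\pi_{k-1}O(d-k)\to\pi_{k-1}O(d)$ is onto for $k=1,2$, so we can frame the normal bundle in such a way that the cell defines a $\theta$-structure on the handle. For $k=0$ there is nothing to choose. The claim now follows from \ref{flag}.

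(2) For $\sigma=(y_0,\ldots,y_q)$ in $Y_q$ and $N$ in $\cat{A}^k$, let $H_\sigma(N)$ be the space of tuples of $\theta$-embeddings $f_i:M_{y_i}\to N$ which agree on $M$ and for which the cores of all the handles have pairwise disjoint images. Without $\theta$-structures, this is an open subspace of the fiber product of the spaces $\Emb(M_{y_i},\interior N)$ over $\Emb(M,\interior N)$, and it is strictly functorial in $N$ and $\sigma$. The space $H_\sigma(N)$ is the pullback of this subspace to the analogous fiber product of mapping spaces of $\Man_\theta$. Hence
\[H_q=\bigsqcup_{\sigma\in Y_q}H_\sigma\]
defines a semi-simplicial object in functors $\cat{A}^k\to\Spc$. It is augmented over $\Map_{\Man_\theta}(M,-)$.

(3) We claim that $H_\sigma$ is corepresentable. For $0<\epsilon\leq 1$, define $H^\epsilon_\sigma$ in the same way with the thinner handles $D^k\times\epsilon D^{d-k}$. Restriction to thinner handles is a trivial fibration between the fiber products, and the condition on the cores can be read off from the restriction. So all the $H_\sigma^\epsilon$ are equivalent to $H_\sigma$.

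For small $\epsilon$ the attaching regions of all the thin handles are disjoint, and we can attach them simultaneously to get a $\theta$-manifold $M_\sigma^\epsilon$. There is a natural inclusion
\[\Map_{\Man_\theta}(M^\epsilon_\sigma,N)\to H_\sigma^\epsilon(N).\]
A compact family in the target lies in the source after decreasing $\epsilon$, because its cores are disjoint. Decreasing $\epsilon$ induces equivalences on both sides. Therefore the inclusion is an equivalence.

It remains to check that $M^\epsilon_\sigma$ is in $\cat{A}^k$. Up to homotopy it is obtained from $M_{y_0}$ by attaching $k$-cells, so it is $k$-connected over $B$. Write $M_\sigma^\epsilon=M\cup U$, where $U$ is the trace of the surgeries on $\partial M$. The map $U\to M^\epsilon_\sigma$ is $2$-connected because $\partial M\to M$ is. The map $\partial M_\sigma^\epsilon\to U$ is $2$-connected because $d-k\geq 3$. This proves the claim.

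(4) We claim that $|H_\bullet(N)|\to\Map_{\Man_\theta}(M,N)$ is an equivalence for $N$ in $\cat{A}^k$. By isotopy extension, each $H_q(N)$ is a Serre fibration over the space of $\theta$-embeddings of $M$. It thus suffices to show that the semi-simplicial space of fibers over a $\theta$-embedding $e$ has contractible realization. Its vertices are the pairs $(y,f)$ with $f:M_y\to N$ extending $e$. Its simplices are the tuples of vertices whose cores are pairwise disjoint in $N$, since disjoint cores have disjoint attaching spheres. This is an open condition, so we may use \ref{flag}.

Take finitely many $k$-cells which make the composite $M\to N\to B$ a $k$-connected map. Since $N\to B$ is $k$-connected, they lift to maps $(D^k,S^{k-1})\to(N,e(M))$. Put $V=N-e(\interior M)$. The maps $\partial M\to M$ and $V\to N$ are $2$-connected. So we can deform the boundaries of the cells into $e(\partial M)$, and then the cells themselves into $V$. By (G), we can make them disjoint neat disks in $V$ which miss the cores of any given finite set of vertices. Tubular neighborhoods of these disks give an attaching map $\phi$ and an extension $f$ of the embedding $e$ over the handles.

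Finally, we lift the path of $\theta$-structures which is part of $e$ to a path of $\theta$-structures on the enlarged manifold, ending at the structure pulled back along $f$. Its starting point $\ell$ extends the structure of $M$ and is $k$-connected. This gives the required vertex $((\phi,\ell),f)$.

(5) The colimit of a corepresentable functor is a point. Using (4), (3) and (1) in turn, we find
\[\colim_{\cat{A}^k}\Map_{\Man_\theta}(M,-)\simeq\big|\colim_{\cat{A}^k}H_\bullet\big|\simeq|Y_\bullet|\simeq *.\qedhere\]
\end{proof}

\subsection{The colimit of a surgery invariant functor}

\begin{theo}\label{colimit theorem}
Let $B$ be $2$-finite. There exist compact $\theta$-manifolds $N$ such that $N\to B$ is $2$-connected. For any such $N$ and any surgery invariant functor $F$, the canonical map
\[F(N)\to\colim_{\Man_\theta}F\]
is an equivalence.
\end{theo}

\begin{proof}
A left Kan extension has the same colimit as the functor that it extends. So \ref{attaching} and \ref{removing} give equivalences
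\[\colim_{\cat{A}^2}F\simeq\colim_{\Man^2_\theta}F\simeq\colim_{\Man_\theta}F.\]
The category $\Man_\theta^2$ has the initial object $\varnothing$. Its cofinal subcategory $\cat{A}^2$ is therefore contractible, and in particular not empty. Every morphism of $\cat{A}^2$ is a $2$-equivalence by the two-out-of-three property. Hence $F$ is constant on $\cat{A}^2$, which proves the theorem for $N$ in $\cat{A}^2$.

For a general $N$, three applications of \ref{removing} give a $2$-connected embedding $N'\to N$ with $N'$ in $\Man_\theta^2$. Then $N'$ is in $\cat{A}^2$ and $F(N')\to F(N)$ is an equivalence.
\end{proof}

\section{The structure spectrum}

In this section we show that $|\hMan_\theta|$ is a delooping of the structure space. The space $B$ is again arbitrary.

\subsection{Definition and delooping}

The space $|\Man_\theta|$ is contractible, since $\varnothing$ is an initial object. The functor $p:\Man_\theta\to\hMan_\theta$ is essentially surjective. Hence $|\hMan_\theta|$ is a connected $\oper{E}_\infty$-space.

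\begin{defi}
The \emph{structure spectrum} $\DS\theta$ is the connective spectrum such that
\[\Omega^{\infty-1}\DS\theta=|\hMan_\theta|.\]
For an object $X$ of $\hMan_\theta$, we write $o(X)$ for the corresponding point of this space.
\end{defi}

Both $\DS\theta$ and $o$ are functorial in $\theta$. The fiber of $|p|$ over $o(X)$ is the space of paths from the base point to $o(X)$, which we call nullhomotopies of $o(X)$. Comparing the fibers of $p$ and of $|p|$ gives a map
\begin{equation}\label{comparison}
S(X)\to\{\text{nullhomotopies of }o(X)\}
\end{equation}
which is natural in the pair $(\theta,X)$.

\begin{prop}\label{delooping}
If $\tau X\to B$ is $2$-connected, then \eqref{comparison} is an equivalence.
\end{prop}

\begin{proof}
The space $\tau X$ is a finite complex, so $B$ is $2$-finite. Consider the simplicial space
\[G_n=\colim_{\hMan_\theta}S^{n+1}\]
obtained from the \v{C}ech nerve of $S\to *$. The values of $S$ are not empty, so this \v{C}ech nerve realizes to the terminal functor. It follows that $|G_\bullet|\simeq|\hMan_\theta|$. By \ref{fibrations}, we have $G_0=|\Man_\theta|\simeq *$, and the map $G_0\to|G_\bullet|$ is $|p|$. More generally, put $F=S\circ p$. For each $0\leq i\leq n$, the $i$-th projection $S^{n+1}\to S$ gives an identification
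\[G_n\simeq\colim_{\Man_\theta}F^n.\]

The object $X$ defines a simplicial map $S(X)^{\bullet+1}\to G_\bullet$. Consider the square
\[\xymatrix{S(X)^{n+1}\ar[r]\ar[d]&G_n\ar[d]\\ S(X)\ar[r]&G_0}\]
induced by the $i$-th vertex of $[n]$. A point of $S(X)$ is a $\theta$-manifold $N$ with an equivalence $E_N\simeq X$. In particular $N\to B$ is $2$-connected. The map between the vertical fibers at this point is the canonical map $F(N)^n\to\colim F^n$. The functor $F^n$ is surgery invariant by \ref{invariance}, so this map is an equivalence by \ref{colimit theorem}. The square is therefore cartesian for all $n$ and $i$.

By \ref{descent}, the square
\[\xymatrix{S(X)\ar[r]\ar[d]&|\Man_\theta|\ar[d]\\ {*}\simeq|S(X)^{\bullet+1}|\ar[r]^-{o(X)}&|\hMan_\theta|}\]
is cartesian as well.
\end{proof}

\subsection{Change of tangential structure}

\begin{theo}\label{structure theorem}
The functor $\theta\mapsto\DS\theta$ preserves filtered colimits and sends $2$-equivalences to equivalences. The map \eqref{comparison} is an equivalence whenever $\tau X\to B$ is a $2$-equivalence. In particular, if $W$ is a compact $\theta$-manifold and $W\to B$ is a $2$-equivalence, then
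\[S(E_W)\simeq\Omega^\infty\DS\theta.\]
\end{theo}

\begin{proof}
(1) By \ref{fibrations}, we have
\[|\hMan_\theta|\simeq\colim_{X\in\hMan_d\op}\Map_{/BO(d)}(\tau X,B).\]
Each $\tau X$ is a finite complex, so this preserves filtered colimits in $B$.

(2) Let $B\to B'$ be a $2$-connected map of finite complexes over $BO(d)$. By \ref{colimit theorem}, there is a compact $\theta$-manifold $N$ which is $2$-connected over $B$, and hence over $B'$. By \ref{delooping}, the map of connected spaces $|\hMan_\theta|\to|\hMan_{\theta'}|$ induces on loop spaces the identity of $S(E_N)$. So it is an equivalence.

(3) An arbitrary $2$-connected map is equivalent to a CW pair $(B',B)$ whose relative cells have dimension at least $3$. It is the filtered colimit of the $2$-connected maps $A\cap B\to A$, where $A$ runs over the finite subcomplexes of $B'$. It is thus inverted by (1) and (2). If $B\to B'$ is a $2$-equivalence, then both spaces are $2$-connected over $LB'$, so this map is inverted too.

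(4) Suppose that $\tau X\to B$ is a $2$-equivalence. The object $X$ lifts tautologically to the tangential structure $\tau X\to BO(d)$. For this lift, \eqref{comparison} is an equivalence by \ref{delooping}. We conclude by (3) and naturality. If $X=E_W$, then $W$ provides a nullhomotopy of $o(X)$, which identifies the target of \eqref{comparison} with $\Omega^\infty\DS\theta$.
\end{proof}

\section{The homotopy type of the cobordism category of bimodules}

In this section we identify the fiber of $|E|$ and show that the resulting fiber sequence splits.

\subsection{The fiber of the comparison functor}

For a functor $E:\cat{C}\to\cat{D}$ and an object $R$ of $\cat{C}$, we write $R/E$ for the category of pairs $(P,x)$ with $P$ in $\cat{C}$ and $x:ER\to EP$.

\begin{prop}\label{duals}
Let $E:\cat{C}\to\cat{D}$ be a symmetric monoidal functor which is essentially surjective and surjective on the components of mapping spaces. Assume that all objects of $\cat{C}$ have duals. Then
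\[|\un/E|\to|\cat{C}|\to|\cat{D}|\]
is a fiber sequence.
\end{prop}

\begin{proof}
We check the hypothesis of \ref{theorem B}. Define functors
\begin{align*}
t_R&:\un/E\to R/E,&(P,x)&\mapsto(R\otimes P,\id\otimes x),\\
s_R&:R/E\to\un/E,&(P,x)&\mapsto(R^\vee\otimes P,x^\flat),
\end{align*}
where $x^\flat:\un\to E(R^\vee\otimes P)$ is adjoint to $x$. On classifying spaces, $s_R$ is the map
\[\colim_{P\in\cat{C}}\cat{D}(\un,E(R^\vee\otimes P))\to\colim_{P\in\cat{C}}\cat{D}(\un,EP).\]
It is an equivalence because the functor $R^\vee\otimes-$ is a right adjoint, hence cofinal. The coevaluation $\un\to R^\vee\otimes R$ defines a natural transformation $\id\to s_Rt_R$. So $|t_R|$ is an equivalence.

Up to equivalence, any morphism of $\cat{D}$ is $Ef$ for some $f:R\to R'$. Let $f^*:R'/E\to R/E$ be precomposition with it. Then $f^*t_{R'}(P,x)=(R'\otimes P,Ef\otimes x)$, and the morphisms $f\otimes\id_P$ form a natural transformation $t_R\to f^*t_{R'}$. Therefore $|f^*|$ is an equivalence.
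\end{proof}

This applies to $E:\Cob_\theta\to\hCob_\theta$, for which $\un/E=\hMan_\theta$. The square defining $\hMan_\theta$ is a square of symmetric monoidal categories which is natural in $\theta$. We obtain a natural fiber sequence of grouplike $\oper{E}_\infty$-spaces
\begin{equation}\label{fiber sequence}
|\hMan_\theta|\stackrel{j}{\longrightarrow}|\Cob_\theta|\longrightarrow|\hCob_\theta|.
\end{equation}
The second map is onto on $\pi_0$, so this is also a cofiber sequence of spectra. Its connecting map is an infinite loop map
\[\alpha:|\hCob_\theta|\to\Omega^{\infty-2}\DS\theta\]
with fiber $|\Cob_\theta|$.

\subsection{The splitting}

A functor is \emph{excisive} if it sends pushout squares to pullback squares.

\begin{prop}\label{null}
Let $K$ and $C$ be functors from $\Spc_{/BO(d)}$ to connective spectra. Assume that $K$ inverts $2$-connected maps, that $C$ is excisive and that $C(\varnothing)\simeq 0$. Then any natural transformation $j:K\to C$ has a natural nullhomotopy.
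\end{prop}

\begin{proof}
For a functor $G$, define $T_1G(B)$ to be the pullback, in connective spectra, of
\[G(BO(d))\to G\big(BO(d)\sqcup_BBO(d)\big)\leftarrow G(BO(d)).\]
There is a natural map $G\to T_1G$, which is an equivalence if $G$ is excisive. Hence $j$ factors as
\[K\to T_1^3K\to T_1^3C\simeq C.\]

The fibers of $BO(d)\sqcup_BBO(d)\to BO(d)$ are the unreduced suspensions of the fibers of $B\to BO(d)$. So if $G\to G'$ is an equivalence on all spaces which are $(r+1)$-connected over $BO(d)$, then $T_1G\to T_1G'$ is an equivalence on all spaces which are $r$-connected over $BO(d)$.

We apply this three times to the map from $K$ to the constant functor with value $K(BO(d))$. That map is an equivalence on spaces which are $2$-connected over $BO(d)$, and constant functors are excisive. We find that $T_1^3K$ is constant on all of $\Spc_{/BO(d)}$. A natural transformation from a constant functor to $C$ factors through the limit of $C$. This limit is the value of $C$ on the initial object $\varnothing$, which is zero.
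\end{proof}

\begin{theo}\label{main theorem}
Let $d\geq 5$. For every $\theta:B\to BO(d)$, there is an equivalence of infinite loop spaces
\[|\hCob_\theta|\simeq\Omega^{\infty-1}\MT\theta\times\Omega^{\infty-2}\DS\theta\]
which is natural in $\theta$. Under it, $|E|$ is the inclusion of the first factor and $\alpha$ is the projection to the second.
\end{theo}

\begin{proof}
Put $K(B)=|\hMan_\theta|$ and $C(B)=|\Cob_\theta|$. The functor $K$ inverts $2$-connected maps by \ref{structure theorem}. The Thom spectrum $\MT\theta$ preserves colimits in $B$, and pullbacks of connective spectra are detected on their infinite loop spaces. So \eqref{GMTW} shows that $C$ is excisive and vanishes on $\varnothing$. By \ref{null}, the map $j$ of \eqref{fiber sequence} is naturally null. Its cofiber $|\hCob_\theta|$ is therefore $C(B)\oplus\Sigma K(B)$.
\end{proof}

\begin{exa}
For framed manifolds, $\MT\theta$ is the sphere $\mathbb{S}^{-d}$. We can take $W=D^d$ in \ref{structure theorem}. The structure space of the disk is $\Omega^{d+1}(\Aut(\oper{E}_d)/\mathrm{Top}(d))$, and it is not contractible (see Section 1.1 and Theorem C of \cite{KK}). For the framed category of bimodules we get
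\[\Omega^2|f\hCob_d|\simeq\Omega^{\infty+d+1}\mathbb{S}\times\Omega^{d+1}\big(\Aut(\oper{E}_d)/\mathrm{Top}(d)\big).\]
In particular $\alpha$ is not null.
\end{exa}

\subsection{The obstruction field theory}

We regard $\alpha$ as a symmetric monoidal functor from $\hCob_\theta$ to the Picard groupoid $\Omega^{\infty-2}\DS\theta$, that is, as an invertible field theory. It is trivialized on $\Cob_\theta$. Given objects $P$ and $Q$ of $\Cob_\theta$, it therefore sends a morphism $X:P\to Q$ of $\hCob_\theta$ to a point $\alpha(X)$ of $\Omega^{\infty-1}\DS\theta$. This assignment is additive under gluing and under disjoint union.

We write $\hCob_\theta(P,Q)'$ for the union of the components on which $\tau X\to B$ is a $2$-equivalence, and $\Cob_\theta(P,Q)'$ for its preimage. The symbol $\Omega_{P,Q}$ denotes the space of paths from $P$ to $Q$.

\begin{theo}\label{obstruction theorem}
Let $d\geq 5$. For all $P$ and $Q$, there is a fiber sequence
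\[\Cob_\theta(P,Q)'\longrightarrow\hCob_\theta(P,Q)'\stackrel{\alpha}{\longrightarrow}\Omega^{\infty-1}\DS\theta.\]
Equivalently, the following square is cartesian:
\[\xymatrix{\Cob_\theta(P,Q)'\ar[r]\ar[d]&\Omega_{P,Q}|\Cob_\theta|\ar[d]\\
\hCob_\theta(P,Q)'\ar[r]&\Omega_{P,Q}|\hCob_\theta|}\]
\end{theo}

\begin{proof}
The two statements are equivalent because $|\Cob_\theta|$ is the fiber of $\alpha$. The square is induced on mapping spaces by a square of symmetric monoidal functors. By duality, we may replace $(P,Q)$ with $(\varnothing,P^\vee\sqcup Q)$, so we assume $P=\varnothing$.

A morphism $X$ is now an object of $\hMan_\theta$. The identification of $|\hMan_\theta|$ with the fiber of $|E|$ sends $o(X)$ to the pair formed by $Q$ and the path defined by $X$. The identification of this fiber with the loop space of $\Omega^{\infty-2}\DS\theta$ applies $\alpha$ to the path and closes it up with the trivialization of $\alpha$ at $Q$. Thus $\alpha(X)$ is $o(X)$, compatibly with the nullhomotopies provided by actual cobordisms. The result follows from \ref{structure theorem}.
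\end{proof}

\section{Applications to diffeomorphism groups}

\subsection{Smoothing families of bimodules}

Let $W$ be a compact $d$-manifold. A \emph{family} over a space $Z$ is a map $X:Z\to B\Aut_\partial(E_W)$. A \emph{smoothing} of $X$ is a lift along
\[\bigsqcup_{W'}B\Diff_\partial(W')\to B\Aut_\partial(E_W).\]
Here $W'$ runs over the manifolds with boundary $\partial W$ and with module equivalent to $E_W$, up to diffeomorphism relative to the boundary. In other words, a smoothing is a smooth bundle over $Z$ with trivialized boundary, together with an identification of its family of modules with $X$.

Each $\tau X_z$ is a space over $BO(d)$, and the spectra $\DS(\tau X_z)$ form a local system on $Z$. We put
\[H^1(Z;\DS(\tau X))=\pi_0\lim_{z\in Z}\Omega^{\infty-1}\DS(\tau X_z).\]

\begin{theo}\label{families}
Let $W$ be any compact manifold of dimension $d\geq 5$ and $X$ a family over any space $Z$. There is a class
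\[o(X)\in H^1(Z;\DS(\tau X)),\]
natural in $Z$, which vanishes if and only if $X$ has a smoothing. In that case the space of smoothings is a torsor under $\lim_{z\in Z}\Omega^\infty\DS(\tau X_z)$.
\end{theo}

\begin{proof}
By \ref{fibrations}, the identity of $\tau X_z$ lifts $X_z$ to an object of $\hMan_{\tau X_z}$, naturally in $z$. The points $o(X_z)$ thus form a section of $z\mapsto\Omega^{\infty-1}\DS(\tau X_z)$, and we let $o(X)$ be its class. By \ref{structure theorem}, the space $S(X_z)$ is naturally equivalent to the space of nullhomotopies of $o(X_z)$. Taking the limit over $Z$ identifies the smoothings of $X$ with the nullhomotopies of the section.
\end{proof}

The local system is constant when the boundary is large enough.

\begin{coro}\label{principal}
Let $W$ be a compact manifold of dimension $d\geq 5$ such that $\partial W\to W$ is $1$-connected. Let $\theta:LW\to BO(d)$ be its tangential $2$-type. There is a fiber sequence
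\[\bigsqcup_{W'}B\Diff_\partial(W')\to B\Aut_\partial(E_W)\to\Omega^{\infty-1}\DS\theta.\]
In particular:
\begin{enumerate}
\item The kernel of $\pi_0\Diff_\partial(W)\to\pi_0\Aut_\partial(E_W)$ is central.
\item The image of $\pi_*\Diff_\partial(W)\to\pi_*\Aut_\partial(E_W)$ contains all commutators and all Samelson products.
\item The manifolds $W'$ are classified by the cokernel of the homomorphism $\pi_0\Aut_\partial(E_W)\to\pi_0\DS\theta$.
\end{enumerate}
\end{coro}

\begin{proof}
The fibers of $\theta$ have no homotopy groups above degree $1$. Up to homotopy, $W$ is obtained from $\partial W$ by attaching cells of dimension at least $2$. So the space of extensions to $W$ of the tautological $\theta$-structure on $\partial W$ is contractible. Hence $B\Aut_\partial(E_W)$ is a component of $\hCob_\theta(\varnothing,\partial W)'$, and \ref{obstruction theorem} gives the fiber sequence.

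The three statements follow from its long exact sequence. For (1), the image of $\pi_2$ of the base of a fibration is central in $\pi_1$ of the fiber. For (2), commutators and Whitehead products vanish in an infinite loop space. For (3), the components of the fiber form a transitive $\pi_0\DS\theta$-set whose stabilizer is the image of $\pi_0\Aut_\partial(E_W)$.
\end{proof}

\begin{rem}
Let $W$ be closed. The first projection of \ref{main theorem} gives a map $B\Aut(E_W)\to\Omega^\infty\MT O(d)$ which extends the parametrized Pontryagin--Thom map on $B\Diff(W)$. The same holds with any tangential structure. So the generalized Miller--Morita--Mumford classes of a smooth bundle, in any cohomology theory, depend only on its family of modules.
\end{rem}

\subsection{Stable homology}

Let $d=2n\geq 6$, let $B$ be connected and let $P$ be a nonempty object of $\Cob_\theta$. We denote by
\[N(P)\subset\Cob_\theta(\varnothing,P),\qquad\widehat N(P)\subset\hCob_\theta(\varnothing,P)\]
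the unions of the components on which the map to $B$ is $n$-connected, and we assume that they are not empty. Let $P=P_0\to P_1\to\cdots$ be a sequence of cobordisms $([0,1]\times P)\#(S^n\times S^n)$ with $\theta$-structures which are admissible in the sense of \cite{GRW17}. Galatius and Randal-Williams prove in \cite[Theorem 1.5]{GRW17} that the map
\begin{equation}\label{GRW}
\colim_gN(P_g)\to\colim_g\Omega_{\varnothing,P_g}|\Cob_\theta|\simeq\Omega^\infty\MT\theta
\end{equation}
is acyclic, meaning that its fibers have the integral homology of a point.

\begin{theo}\label{stable homology}
In this situation, there is an acyclic map
\[\colim_g\widehat N(P_g)\to\Omega^\infty\MT\theta\times\Omega^{\infty-1}\DS\theta.\]
\end{theo}

\begin{proof}
Restrict the squares of \ref{obstruction theorem} to $\widehat N(P_g)$ and take their colimit. The result is a cartesian square whose top map is \eqref{GRW}. By \ref{main theorem}, its right vertical map is the inclusion of $\Omega^\infty\MT\theta$ in the product above. This inclusion is onto on components, because $\DS\theta$ is connective. So each fiber of the bottom map is a fiber of \eqref{GRW}.
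\end{proof}

Let $W_{g,1}$ be the complement of an open disk in $\#^g(S^n\times S^n)$, and let $\theta_n$ be the $n$-connected cover of $BO(2n)$. By \ref{structure theorem}, the spectrum $\DS\theta_n$ agrees with the structure spectrum for framings.

\begin{coro}\label{finite genus}
For $2n\geq 6$, there is a map
\[B\Aut_\partial(E_{W_{g,1}})\to\Omega^\infty_0\MT\theta_n\times\Omega^{\infty-1}\DS\theta_n\]
which is an isomorphism on $H_i(-;\mathbb{Z})$ for $2i\leq g-5$.
\end{coro}

\begin{proof}
We may assume $g\geq 5$. The pair $(W_{g,1},S^{2n-1})$ is $(n-1)$-connected, and the fibers of $\theta_n$ have no homotopy groups above degree $n-1$. As in \ref{principal}, a $\theta_n$-structure on $W_{g,1}$ therefore identifies $B\Aut_\partial(E_{W_{g,1}})$ with a component of $\widehat N(S^{2n-1})$.

Let $W'$ be a manifold lying over this component. The right vertical map in \ref{obstruction theorem} is injective on components by \ref{main theorem}. So $W'$ and $W_{g,1}$ have the same class in $\pi_0\MT\theta_n$. Since \eqref{GRW} is bijective on components, they become diffeomorphic relative to the boundary after connected sum with the same number of copies of $S^n\times S^n$. These summands can be cancelled, because the manifolds are simply connected and $W_{g,1}$ splits off a copy of $S^n\times S^n$ \cite[Theorem D]{Kre}. Hence $W'$ is diffeomorphic to $W_{g,1}$ relative to the boundary.

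By \ref{obstruction theorem} and \ref{main theorem}, we now have a map of spaces over $\Omega^{\infty-1}\DS\theta_n$ as in the statement, which on fibers is
\[B\Diff_\partial(W_{g,1})\to\Omega_0^\infty\MT\theta_n.\]
The latter is a homology isomorphism for $2i\leq g-3$ by \cite[Corollary 1.8]{GRW17}. The relative Serre spectral sequence shows that the relative homology of the map of total spaces vanishes for $2i\leq g-3$, which gives the stated range.
\end{proof}

\appendix

\section{Tools for computing homotopy colimits}

We state here the four general results used in the text.

\begin{prop}\label{flag}
Let $Z_0$ be a topological space with an open symmetric relation. Let $Z_q\subset Z_0^{q+1}$ be the subspace of tuples whose entries in distinct positions are related. Assume that for every finite subset of $Z_0$, including the empty one, some point is related to all of its elements. Then $|Z_\bullet|$ is weakly contractible.
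\end{prop}

\begin{proof}
This is \cite[Theorem 6.2]{GRW14} for a flag complex augmented over a point.
\end{proof}

\begin{prop}\label{van Kampen}
Let $U$ be a functor from a small ordinary category $\cat{J}$ to the poset of open subsets of a topological space $X$. Assume that, for each $x\in X$, the full subcategory of objects $j$ with $x\in U(j)$ has contractible classifying space. Then the map from the homotopy colimit of $U$ to $X$ is a weak equivalence.
\end{prop}

\begin{proof}
See \cite[Theorem A.3.1]{HA}.
\end{proof}

\begin{prop}\label{descent}
Let $X_\bullet\to Y_\bullet$ be a map of simplicial spaces such that $X_n\to X_0\times_{Y_0}Y_n$ is an equivalence for all $n$ and each vertex of $[n]$. Then $X_0\to|X_\bullet|\times_{|Y_\bullet|}Y_0$ is an equivalence.
\end{prop}

\begin{proof}
By pasting of pullbacks, the square associated to any morphism of $\Delta$ is cartesian. The conclusion is descent for colimits of spaces \cite[Theorem 6.1.3.9]{HTT}.
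\end{proof}

\begin{prop}\label{theorem B}
Let $\cat{C}\to\cat{D}$ be a functor. Assume that every morphism $x\to y$ of $\cat{D}$ induces an equivalence $|\cat{C}\times_{\cat{D}}\cat{D}_{y/}|\to|\cat{C}\times_{\cat{D}}\cat{D}_{x/}|$. Then $|\cat{C}\times_{\cat{D}}\cat{D}_{x/}|$ is the fiber of $|\cat{C}|\to|\cat{D}|$ over $x$.
\end{prop}

\begin{proof}
This is Quillen's Theorem B. For $\infty$-categories, see \cite[Section 4.6]{Cis}.
\end{proof}

\end{document}
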